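\documentclass{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\Res}{Res}

\title{Optimal $L^2$-smoothing for Radon-like operators with vanishing rotational curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We ask how many derivatives in $L^2$ can be gained by averaging over $n$-dimensional submanifolds of codimension $m$. Nonvanishing rotational curvature gives $n/2$, but is impossible for most $n$ and $m$. For $m \leq n^2$ the optimal gain is shown to be $n/2 - \sqrt{m}/6 + O(\log n)$. Once $m \geq C \log^2 n$ it is attained, and is given exactly by an invariant of linear spaces of real matrices. For $n^{k-1} \ll m \ll n^k$ with $k \geq 3$, it is asymptotic to $n/k$. We also prove the sharp $L^2$ estimate for generic oscillatory integral operators and generic Radon-like operators in all large dimensions.
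\end{abstract}

\section{Main Results}

An average over $n$-dimensional submanifolds gains $n/2$ derivatives in $L^2$ when its Phong--Stein rotational curvature \cite{ps86} does not vanish. Gressman \cite{g13} observed that this hypothesis can be met only if the codimension is at most the Radon--Hurwitz number of $n$, which is $O(\log n)$. He also showed that, in codimension $n$, its failure need cost nothing but an endpoint in the $L^p \to L^q$ theory. Here we determine the cost in the $L^2$-Sobolev theory. We also give a third-order condition which replaces rotational curvature and yields the optimal estimate.

Let $d = n+m$. In suitable local coordinates, a Radon-like operator of dimension $n$ and codimension $m$ on $\R^d$ has the form
\begin{equation}
R f(x) := \int_{\R^n} f(y, \Phi(x,y))\, a(x,y)\, dy, \qquad x \in \R^d. \label{radon}
\end{equation}
Here $\Phi$ is a smooth map into $\R^m$ such that $\Phi_x$ has rank $m$, and $a$ is smooth, compactly supported and not identically zero. We say that $R$ \emph{gains $s$ derivatives} if it maps $L^2$ boundedly to the Sobolev space $L^2_s$. Let $s(n,m)$ be the supremum of the gains of all operators \eqref{radon}.

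Let $c(n,m)$ be the least integer $c$ for which there is a linear map $A$ from $\R^m$ to the real $n \times n$ matrices such that $A(\xi)$ has corank at most $c$ for all $\xi \neq 0$. Nonvanishing rotational curvature is possible exactly when $c(n,m) = 0$. Our main result is the following.

\begin{theorem} \label{mainthm}
For $1 \leq m \leq n^2$,
\[ \frac{n}{2} - \frac{\max\{\sqrt{m},80\}}{6} \leq s(n,m) \leq \frac{n}{2} - \frac{c(n,m)}{6} \leq \frac{n}{2} - \frac{\sqrt{m}}{6} + \frac{\log_2 n + 8}{12}. \]
If in addition $\sqrt{m} \geq 3 \log_2 n + 100$, then
\[ s(n,m) = \frac{n}{2} - \frac{c(n,m)}{6}, \]
and this gain is attained with $\Phi$ a cubic polynomial.
\end{theorem}

In the setting $m=n$ of \cite{g13}, the unavoidable loss is therefore asymptotic to $\sqrt{n}/6$ derivatives. When $m$ reaches $n^2$, the optimal gain has fallen to about $n/3$. Beyond that point it descends in steps.

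\begin{theorem} \label{large}
For each integer $k \geq 3$ there is a constant $C_k$ such that $s(n,m) \leq n/k$ whenever $m \geq C_k n^{k-1}$. If $n \to \infty$ and $m = o(n^k)$, then $s(n,m) \geq (1-o(1))\, n/k$. In particular, for every noninteger $\mu > 2$,
\[ \lim_{n \to \infty} \frac{s(n, \lfloor n^\mu \rfloor)}{n} = \frac{1}{\lceil \mu \rceil}. \]
\end{theorem}

These theorems concern the best operator, and allow $a$ to have small support. A generic operator on a fixed region has worse singularities, which no perturbation removes. We find the sharp estimate for this problem too, both for \eqref{radon} and for the operators
\begin{equation}
T_\lambda f(x) := \int_{\R^N} e^{i \lambda S(x,y)} a(x,y) f(y)\, dy, \qquad x \in \R^N, \quad \lambda \geq 1, \label{oio}
\end{equation}
where $S$ is real and smooth and $a \in C_c^\infty$. Operator norms are taken on $L^2$ unless stated otherwise.

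\begin{theorem} \label{generic}
Consider amplitudes supported in a fixed closed ball.
\begin{enumerate}
\item Let $\gamma = \lfloor \sqrt{2N} \rfloor \geq 80$. For an open dense set of phases $S$ in the $C^\infty$ topology, $\|T_\lambda\| \leq C \lambda^{-N/2 + \gamma/6}$.
\item Let $\gamma = \lfloor \sqrt{2d-1} \rfloor$, and suppose $80 \leq \gamma \leq n$. For an open dense set of maps $\Phi$ as in \eqref{radon}, $R$ gains $n/2 - \gamma/6$ derivatives.
\end{enumerate}
In each case there is a nonempty open set of $S$ or $\Phi$ for which the exponent cannot be improved.
\end{theorem}

The estimates in theorems \ref{mainthm} and \ref{generic} come from a pointwise criterion. At $z = (x,y)$, let $K_X$ and $K_Y$ be the kernels of the mixed Hessian $H(z) = S_{xy}(z)$ in the $x$ and $y$ variables, and let $c(z)$ be their common dimension. For $1 \leq j \leq c(z)$, let $\alpha_j(z)$ be the largest dimension of a subspace $Z$, contained either in $K_X$ or in $K_Y$, such that
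\[ \partial_\zeta \partial_u \partial_v S(z) = 0 \qquad (\zeta \in Z,\ u \in U,\ v \in V) \]
for some $j$-dimensional subspaces $U \subset K_X$ and $V \subset K_Y$. Given an integer $\gamma \geq 1$, we call $z$ \emph{$\gamma$-admissible} if $c(z) \leq \gamma$ and
\begin{equation}
\alpha_j(z) = 0 \quad \text{or} \quad j + 2 \alpha_j(z) < \gamma \qquad \text{whenever } \gamma/3 \leq j \leq c(z). \label{adm}
\end{equation}
At a point of corank one, $1$-admissibility is the two-sided fold condition.

\begin{theorem} \label{pointwise}
Every $\gamma$-admissible point has a neighborhood such that
\[ \|T_\lambda\| \leq C \lambda^{-N/2 + \gamma/6} \]
for all amplitudes supported there. For any phase, if $a(z_0) \neq 0$, then $\|T_\lambda\| \geq C^{-1} \lambda^{-N/2 + c(z_0)/6}$ for large $\lambda$.
\end{theorem}

At a point of corank $c$, H\"ormander's theorem \cite{hor} bounds the loss by $c/2$. The loss $1/6$ for two-sided folds is due to Melrose and Taylor \cite{mt} and Pan and Sogge \cite{pan}. Phong and Stein \cite{ps97} treated all analytic phases with $N=1$, and Greenleaf and Seeger \cite{gs} survey the theory, which mostly concerns corank one. The closest results in higher corank are those of Greenleaf, Pramanik and Tang \cite{gpt} on generic homogeneous phases, including cubics with $N=2$, and of Gressman \cite{g09} on approximately homogeneous Radon-like operators. Both exploit the fact that a generic mixed Hessian retains some rank away from the origin. For scalar oscillatory integrals, Gressman \cite{g08} obtained the loss $c/6$ under conditions on third derivatives, and Arnold (see \cite{agv}) conjectured that the worst loss in generic $l$-parameter families is asymptotic to $\sqrt{2l}/6$. Theorem \ref{generic} is an operator counterpart of that prediction.

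As in \cite{ps97}, we decompose according to the size of the Hessian and sum by almost orthogonality. The difficulty is that a generic phase has strata of every corank up to $\gamma$, each accumulating on the next, with no homogeneity and no gaps between singular values. Lemma \ref{cover} below controls all of these strata without requiring gaps.

We have not optimized the constant $80$, and we do not determine the exact exponents below this threshold. When $m$ is comparable to $n^k$, $k \geq 3$, theorem \ref{large} only places $s(n,m)/n$ between $1/(k+1) - o(1)$ and $1/k$.

The last inequality of theorem \ref{mainthm} is topological, and we prove it first. The case of corank zero was settled by Adams, Lax and Phillips \cite{alp}; for related problems with positive corank, see \cite{ffl,causin}. We use the classical method of Euler classes in $K$-theory.

\begin{proposition} \label{top}
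If $1 \leq m \leq n^2$, then $c(n,m) \geq \sqrt{m} - \frac12 \log_2 n - 4$.
\end{proposition}
\begin{proof}
Suppose that $A(\xi)$ has corank at most $c$ for all $\xi \neq 0$. Put $q = \lfloor n/2 \rfloor$ and replace $A$ by its upper left $2q \times 2q$ block, which has corank at most $c+1$. Choose $k$ with $c+2 \leq 2k \leq c+3$. If $k \geq q$, then $c \geq n-4$ and we are done. So assume $k < q$.

Let $M$ be the manifold of flags $W_1 \subset \cdots \subset W_k$ of isotropic subspaces of $\C^{2q}$, with $\dim W_i = i$. Let $t_i$ be the line bundle $(W_i/W_{i-1})^*$. The real bundle $E = (W_k \oplus \overline{W_k}) \cap \R^{2q}$ has rank $2k$, and its complexification is $\bigoplus_i (t_i \oplus t_i^{-1})$. Identify the target of $A(\xi)$ with $\C^q$, and let $L$ be the complexified tautological bundle on $\R P^{m-1}$. Since $2k > c+1$, the restrictions $A(\xi)|_E$ define a nowhere vanishing section of $(L \otimes E_{\C})^{\oplus q}$ over $\R P^{m-1} \times M$. Its Koszul complex is exact. With $u_i = t_i + t_i^{-1} - 2$, this gives
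\begin{equation}
\prod_{i=1}^k \big( 2 - L(u_i+2) \big)^q = 0 \quad \text{in } K(\R P^{m-1}) \otimes K(M). \label{euler}
\end{equation}
We have used $L^2=1$ and the K\"unneth formula, which applies because $M$ has only even-dimensional cells.

Recall from \cite{adams} that $K(\R P^{m-1}) = \Z \oplus \Z/2^f$, where $f = \lfloor (m-1)/2 \rfloor$ and $L-1$ generates the second summand. Multiply \eqref{euler} by $\prod_i t_i^{i-q} u_i^{i-1}$ and apply the holomorphic Euler characteristic $\chi : K(M) \to \Z$. The result has the form $b_0 + b_1 L = 0$ with $b_0,b_1 \in \Z$. Hence $b_0 = -b_1$ and $2^f$ divides $b_1$. The integer $b_0 - b_1$ is found by formally setting $L=-1$, so
\begin{equation}
2^{f+1} \ \text{ divides } \ \Delta := \chi \Big( \prod_{i=1}^k t_i^{i-q} u_i^{i-1} (4+u_i)^q \Big). \label{divides}
\end{equation}

To compute $\Delta$, put $u = t + t^{-1} - 2$ and consider the polynomial
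\[ h(r) := \binom{r+2q-1}{2q-1} = \Res_{t=1}\, t^{r+q} u^{-q} \frac{dt}{t}. \]
The Borel--Weil--Bott theorem and Weyl's determinantal formula for orthogonal characters \cite[\S 24.2]{fh} give
\[ \chi(t_1^{l_1} \cdots t_k^{l_k}) = \det \big( h(l_i - i + j) - h(l_i - i - j) \big)_{i,j \leq k} \]
when $l_1 \geq \cdots \geq l_k$ are large. Both sides are polynomials in $l$, so this holds on all of $\Z^k$. Thus $\Delta$ is the determinant with entries
\[ \Res_{t=1}\, u^{i-1-q} (4+u)^q (t^j - t^{-j}) \frac{dt}{t}. \]
Now $(t^j - t^{-j})\, dt/t = p_{j}(u)\, du$, where $p_j$ is monic of degree $j-1$. Column operations replace $p_j$ by $u^{j-1}$. Since $u$ has a double zero at $t=1$, the entries become $2 \cdot 4^{i+j-1} \binom{q}{i+j-1}$. By the dual Jacobi--Trudi and hook-content formulas for the $k \times k$ square,
\[ |\Delta| = 2^{k + 2k^2} \left| \det \binom{q}{i+j-1} \right| = 2^{k+2k^2} \prod_{i=1}^k \binom{q+k-i}{k} \Big/ \binom{k+i-1}{k}. \]
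In particular $\Delta \neq 0$. By Kummer's theorem, each binomial coefficient in the numerator has $2$-adic valuation at most $\log_2 n$. So \eqref{divides} gives $m/2 \leq f+1 \leq k + 2k^2 + k \log_2 n$. Hence $\sqrt{m} \leq 2k + \frac12(1 + \log_2 n)$, and $2k \leq c+3$ completes the proof.
\end{proof}

\section{Proofs of theorems \ref{mainthm}, \ref{generic} and \ref{pointwise}}

We begin with a covering lemma for the set on which a family of matrices has several small singular values. The idea is to compare two points of this set by pairing the approximate kernel at one with the approximate cokernel at the other. We write $P_U$ for orthogonal projection onto $U$.

\begin{lemma} \label{cover}
Let $A(w,p)$ be a linear map between Euclidean spaces and let $G(w,p)$ be a vector, both smooth in $(w,p)$ near $(w_0,p_0)$. Fix integers $i,j$ and a number $\alpha \geq 0$. Suppose that for all subspaces $U \subset \ker A(w_0,p_0)$ and $V \subset \ker A(w_0,p_0)^*$ of dimensions $i$ and $j$, the space of $w$-directions
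\[ Z_{U,V} := \{ \zeta : \partial_\zeta G(w_0,p_0) = 0,\ P_V\, \partial_\zeta A(w_0,p_0)\, P_U = 0 \} \]
has dimension at most $\alpha$. Then there are a ball $B$ about $w_0$ and a constant $C$ such that the following holds for all $p$ near $p_0$, all $\eta$, and all $0 < r \leq \rho$. Let $W$ be the set of $w \in B$ for which
\begin{equation}
|G(w,p) - \eta| \leq r, \qquad \|A(w,p) P_U\| \leq r, \qquad \|P_V A(w,p)\| \leq r \label{witness}
\end{equation}
for some subspaces $U,V$ of dimensions $i,j$. Then the part of $W$ in any ball of radius $\rho$ is covered by $C (\rho/r)^\alpha$ balls of radius $r$.
\end{lemma}
\begin{proof}
Take a pair $(U_0,V_0)$ as in the hypothesis and put $Z = Z_{U_0,V_0}$. The linear map whose kernel defines $Z$ is bounded below on $Z^\perp$. By Taylor's theorem, for $(U,V)$ in a product neighborhood $\mathcal U \times \mathcal V$ of $(U_0,V_0)$, for $w, \tilde w$ near $w_0$, and for $p$ near $p_0$,
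\begin{equation}
\begin{split}
\dist(w - \tilde w, Z) \leq{}& C |G(w,p) - G(\tilde w,p)| \\ &+ C \|P_V (A(w,p) - A(\tilde w,p)) P_U\| + \tfrac12 |w - \tilde w|.
\end{split} \label{taylor}
\end{equation}
Finitely many such products cover the compact set of pairs $(U_0,V_0)$. If $B$, $|p-p_0|$ and $r$ are small enough, every pair satisfying \eqref{witness} lies in one of them. For larger $r$ the conclusion is trivial.

Suppose that $w$ and $\tilde w$ satisfy \eqref{witness} with pairs $(U,V)$ and $(\tilde U, \tilde V)$ in the same product. Then $(U,\tilde V)$ also lies in that product, and
\[ \|P_{\tilde V} (A(w,p) - A(\tilde w,p)) P_U\| \leq \|A(w,p) P_U\| + \|P_{\tilde V} A(\tilde w,p)\| \leq 2r. \]
By \eqref{taylor}, $|w - \tilde w| \leq 2 |P_Z(w - \tilde w)| + 8Cr$. The projection of a ball of radius $\rho$ to $Z$ is covered by $O((\rho/r)^\alpha)$ sets of diameter $r$, and the lemma follows.
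\end{proof}

\begin{proof}[Proof of theorem \ref{pointwise}]
Let the point be $z_0 = 0$, and write $c = c(z_0)$ and $\alpha_j = \alpha_j(z_0)$.

For the lower bound, make linear changes of $x$ and of $y$, and discard terms depending on $x$ alone or on $y$ alone. Then $S = x' \cdot y' + O(|z|^3)$, where $x = (x',x'')$ and $y=(y',y'')$ lie in $\R^{N-c} \times \R^c$. For small $\epsilon$, the function $\lambda S$ is small on $Q \times Q$, where $Q = \{|x'| \leq \epsilon \lambda^{-1/2},\ |x''| \leq \epsilon \lambda^{-1/3}\}$. Therefore $\|T_\lambda\| \gtrsim |Q| \approx \lambda^{-N/2 + c/6}$.

For the upper bound, put $k = \lceil \gamma/3 \rceil$. If $c < k$, we freeze $x''$ and $y''$ and apply H\"ormander's theorem to get $\|T_\lambda\| \lesssim \lambda^{-(N-c)/2}$. This suffices since $c/2 < \gamma/6$. So assume $c \geq k$.

Let $\sigma_1(z) \leq \cdots \leq \sigma_N(z)$ be the singular values of $H(z)$, and put
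\[ \delta = \lambda^{-1/3}, \qquad r_j(z) = \delta + \sigma_j(z). \]
The functions $r_j$ are Lipschitz, uniformly in $\lambda$. We may take $\lambda$ so large and the support of $a$ so small that $r_c \leq 1$ there, while $\sigma_j \gtrsim 1$ for $j > c$. Fix a small $\epsilon>0$. A Whitney decomposition gives $a = \sum_\nu a_\nu$, where $a_\nu$ is supported in the ball of radius $\epsilon r_k(z_\nu)$ about a point $z_\nu = (x_\nu,y_\nu)$ in the support of $a$, and $|\partial^\beta a_\nu| \lesssim r_k(z_\nu)^{-|\beta|}$. The concentric balls of one tenth the radius are disjoint, so there are $O(\delta^{-2N})$ terms. Let $T_\nu$ be the operator with amplitude $a_\nu$.

Sort the indices $\nu$ into classes according to the numbers $\rho_j \in \{\delta, 2\delta, 4\delta, \ldots\}$ for which $\rho_j \leq r_j(z_\nu) < 2 \rho_j$, $k \leq j \leq c$. Thus
\[ \delta \leq \rho_k \leq \cdots \leq \rho_c \leq \rho_{c+1} := 1. \]
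We first claim that
\begin{equation}
\|T_\nu\| \lesssim \lambda^{-(N-c)/2} \rho_k^{k-1} \prod_{j=k}^c (\lambda \rho_j)^{-1/2}. \label{single}
\end{equation}
Write $r = r_k(z_\nu)$ and $\sigma_i = \sigma_i(z_\nu)$, and make orthogonal changes of $x$ and $y$ so that $H(z_\nu) = \mathrm{diag}(\sigma_i)$. Let $I = \{i : \sigma_i \geq r/2\}$ and $D = \mathrm{diag}(\sigma_i)_{i \in I}$. Freeze $x_i$ and $y_i$ for $i \notin I$, and call the resulting operator $T$. The kernel of $TT^*$ has phase $\psi(y) = S(x,y) - S(\tilde x,y)$, and
\[ \nabla \psi = D(x - \tilde x) + O(\epsilon r |x - \tilde x|), \qquad |\partial^\beta \psi| \lesssim |x - \tilde x| \lesssim r^{-1} |D(x - \tilde x)|. \]
Integration by parts bounds this kernel by $C r^{|I|} (1 + \lambda r |D(x - \tilde x)|)^{-2N}$. Schur's test then gives $\|T\| \lesssim \prod_{i \in I} (\lambda \sigma_i)^{-1/2}$. Integrating over the frozen variables contributes a factor $O(r)$ for each $i \notin I$.

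Each of these $N$ factors is $O(r)$, because $(\lambda r)^{-1/2} \leq r$. For $i \geq k$ the factor is also $O((\lambda r_i(z_\nu))^{-1/2})$. This is clear if $i \in I$. If $i \geq k$ and $i \notin I$, then $\sigma_k < r/2$, so $r < 2 \delta$ and $\sigma_i < \delta$, and both quantities are comparable to $\delta$. This proves \eqref{single}.

Next let $\nu$ and $\mu$ belong to the same class. Then $T_\nu T_\mu^* = 0$ unless $|y_\mu - y_\nu| \lesssim \rho_k$. Moreover $\|T_\nu T_\mu^*\| = O(\lambda^{-M})$ for every $M$ unless
\begin{equation}
|\nabla_y S(x_\mu,y_\nu) - \nabla_y S(x_\nu,y_\nu)| \leq C \rho_k. \label{fiber}
\end{equation}
Indeed, if \eqref{fiber} fails for a large $C$, the phase in the kernel of $T_\nu T_\mu^*$ has gradient at least $\rho_k$. Each integration by parts then gains $(\lambda \rho_k^2)^{-1} \leq \lambda^{-1/3}$.

Fix $\nu$ and count the remaining indices $\mu$. They satisfy \eqref{fiber} and $\sigma_j(x_\mu,y_\nu) \leq C \rho_j$ for $k \leq j \leq c$. Lemma \ref{cover} applies with $w=x$, $p=y$, $A = H$, $G = \nabla_y S$, both dimensions equal to $j$, and $\alpha = \alpha_j$, since $\partial_\zeta G(z_0) = 0$ means that $\zeta \in K_X$. Apply it successively for $j = c, c-1, \ldots, k$, with radii $C\rho_j$ and $C\rho_{j+1}$. The points $x_\mu$ are then covered by
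\begin{equation}
O \Big( \prod_{j=k}^c (\rho_{j+1}/\rho_j)^{\alpha_j} \Big) \label{count}
\end{equation}
balls of radius $C \rho_k$. Each ball accounts for $O(1)$ indices, because the $z_\mu$ are separated at scale $\rho_k$ and $|y_\mu - y_\nu| \lesssim \rho_k$. Exchanging $x$ and $y$ gives the same count for $T_\nu^* T_\mu$.

By the Cotlar--Stein lemma, the sum of the $T_\nu$ over a class has norm at most the product of the right side of \eqref{single} and \eqref{count}, plus $O(\lambda^{-M})$. Put $\tau_0 = \rho_k/\delta$ and $\tau_j = \rho_{j+1}/\rho_j$ for $k \leq j \leq c$. These numbers are at least $1$, and their product is $1/\delta$. Since $(\lambda \delta)^{-1/2} = \delta$, our bound is a constant times
\[ \lambda^{-\frac N2 + \frac c6}\, \tau_0^{\frac{3(k-1)-c}{2}} \prod_{j=k}^c \tau_j^{\alpha_j - \frac{c-j}{2}} = \lambda^{-\frac N2 + \frac \gamma 6}\, \tau_0^{\frac{3(k-1)-\gamma}{2}} \prod_{j=k}^c \tau_j^{\alpha_j - \frac{\gamma-j}{2}}. \]
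On the right, the choice of $k$ and \eqref{adm} make every exponent negative, except that the exponent of $\tau_c$ may be zero. The other $\tau$'s are powers of two and determine the class. The sum over all classes is therefore $O(\lambda^{-N/2+\gamma/6})$.
\end{proof}

To pass to \eqref{radon}, we use the phase
\begin{equation}
S(x;y,\xi) = \xi \cdot \Phi(x,y), \qquad \xi \in \R^m \setminus \{0\}, \label{phase}
\end{equation}
with $N = d$. Its mixed Hessian pairs a vector $\zeta$ with a vector $(\eta,\omega)$ to give $\xi \cdot \Phi_{xy}(\zeta,\eta) + \omega \cdot \Phi_x \zeta$. Its corank is therefore that of the $n \times n$ form
\begin{equation}
\xi \cdot \Phi_{xy} \quad \text{on} \quad \ker \Phi_x \times \R^n, \label{rot}
\end{equation}
which is the rotational curvature matrix. Corank and admissibility are unchanged when $\xi$ is rescaled.

\begin{lemma} \label{sobolev}
Suppose that $(x_0;y_0,\xi)$ is $\gamma$-admissible for all $\xi \neq 0$. Then $R$ gains $n/2 - \gamma/6$ derivatives whenever $a$ is supported sufficiently near $(x_0,y_0)$. If $a(x_0,y_0) \neq 0$ and \eqref{rot} has corank $c$ there for some $\xi \neq 0$, then $R$ gains at most $n/2 - c/6$ derivatives.
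\end{lemma}
\begin{proof}
Take a dyadic partition of unity in the frequency dual to the last $m$ variables of $f$, with terms $\varphi(\xi/\lambda)$. Write $R = R_0 + \sum_\lambda R_\lambda$ accordingly. The low-frequency part $R_0$ maps $L^2$ into every Sobolev space. By Plancherel's theorem, $\|R_\lambda\|$ is a constant multiple of $\lambda^{m/2} \|T_\lambda\|$, where $T_\lambda$ has phase \eqref{phase} and amplitude $a(x,y) \varphi(\xi)$.

Let $s = n/2 - \gamma/6$. Since $R$ is bounded on $L^2$, we may assume $s > 0$. Differentiating $R_\lambda f$ only changes the amplitude and introduces powers of $\lambda$. So theorem \ref{pointwise} and a finite partition of unity in $\xi$ give
\begin{equation}
\|R_\lambda\|_{L^2 \to L^2_l} \lesssim \lambda^{l-s}, \qquad l = 0,1,2,\ldots. \label{dyadic}
\end{equation}
If $\Pi_\mu$ is a Littlewood--Paley projection on $\R^d$ and $l > s$, it follows that
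\[ \mu^s \|\Pi_\mu R_\lambda\| \lesssim \min\{ (\mu/\lambda)^s, (\lambda/\mu)^{l-s} \}. \]
The $R_\lambda$ act on boundedly overlapping sets of frequencies, so Schur's test shows that $R$ gains $s$ derivatives.

Conversely, $|\nabla_x (\xi \cdot \Phi)| \approx |\xi|$. Integration by parts in $x$ shows that, for small $\epsilon$, the part of $R_\lambda$ with output frequency below $\epsilon \lambda$ has norm $O(\lambda^{-M})$. A gain of $s \geq 0$ derivatives thus implies $\|R_\lambda\| \lesssim \lambda^{-s}$. Now apply the lower bound of theorem \ref{pointwise}.
\end{proof}

We next show that condition \eqref{adm} fails only in very high codimension.

\begin{lemma} \label{codim}
Let $\gamma \geq 80$. Among the $3$-jets of phases at a point $z$, those with $c(z) > \gamma$ form a semialgebraic set of codimension at least $(\gamma+1)^2$. Those with $c(z) \leq \gamma$ which violate \eqref{adm} form a semialgebraic set of codimension greater than $\frac32 \gamma^2$. For each fixed $\xi \neq 0$, the same statements hold among the $3$-jets of maps $\Phi$, with the phase \eqref{phase}.
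\end{lemma}
\begin{proof}
The sets are semialgebraic by the Tarski--Seidenberg theorem. Square matrices of corank $c$ have codimension $c^2$, which proves the first assertion.

Suppose that $c(z) = c \leq \gamma$ and that \eqref{adm} fails at $j$. Then $\alpha_j \geq e$, where $e = \max\{1, \lceil (\gamma-j)/2 \rceil\}$. Note that
\[ j \geq 27, \qquad 1 \leq e \leq j, \qquad \gamma \leq j + 2e. \]
There is thus a triple $(Z,U,V)$ as in the definition of $\alpha_j$, with $\dim Z = e$. Suppose $Z \subset K_X$; the other case is symmetric. Such triples depend on $e(c-e) + 2j(c-j)$ parameters. The image of $Z \otimes U$ in $\mathrm{Sym}^2 K_X$ has dimension at least $ej - \binom{e}{2}$, so each triple imposes at least $j (ej - \binom e2)$ independent linear conditions on the third derivatives. With $c = j+t$, the codimension is at least
\begin{align*}
c^2 + j \Big( ej - \binom e2 \Big) - e(c-e) - 2j(c-j) &= (e+1) j \Big( j - \frac e2 \Big) + t^2 - et + e^2 \\ & \geq (e+1) j \Big( j - \frac e2 \Big).
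\end{align*}
The function $(e+1) j (j - e/2) - \frac32 (j+2e)^2$ is concave in $e$. It equals $\frac12 j^2 - 7j - 6$ at $e=1$ and $\frac12 j^2 (j-26)$ at $e=j$. Both values are positive, so the codimension exceeds $\frac32 \gamma^2$.

For the phase \eqref{phase}, fix the $1$-jet of $\Phi$. The matrix \eqref{rot} is then a surjective linear function of the second derivatives. Now fix the $2$-jet. The map $(\eta,\omega) \mapsto \eta$ is injective on $K_Y$, because $\Phi_x$ has rank $m$. Varying $\xi \cdot \Phi_{xxy}$ and $\xi \cdot \Phi_{xyy}$ therefore changes the third derivative of $S$ by an arbitrary linear form on $\mathrm{Sym}^2 K_X \otimes K_Y$ and on $K_X \otimes \mathrm{Sym}^2 K_Y$. The same count applies.
\end{proof}

\begin{proof}[Proof of theorem \ref{mainthm}]
The matrix \eqref{rot} is linear in $\xi$, so at every point it has corank at least $c(n,m)$ for some $\xi \neq 0$. Lemma \ref{sobolev} and proposition \ref{top} give the upper bounds.

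For the lower bound, take $\gamma = \max\{ \lfloor \sqrt{m-1} \rfloor, 80\}$. Then $m-1 < (\gamma+1)^2 \leq \frac32 \gamma^2$. Unit vectors $\xi$ depend on $m-1$ parameters. By lemma \ref{codim}, the $3$-jets of $\Phi$ at the origin which are inadmissible for some $\xi$ form a set of positive codimension. Choose a cubic polynomial outside this set and apply lemma \ref{sobolev}.

Finally, suppose that $\sqrt m \geq 3 \log_2 n + 100$, and take $\gamma = c(n,m)$. Proposition \ref{top} gives $\gamma \geq \frac56 \sqrt m$, so $\gamma \geq 80$ and $m \leq \frac32 \gamma^2$. The jets for which \eqref{rot} has corank at most $\gamma$ for every unit $\xi$ form an open set. This set is nonempty: write $x = (u,v) \in \R^n \times \R^m$, take $A$ as in the definition of $c(n,m)$, and put $\xi \cdot \Phi = \xi \cdot v + u \cdot A(\xi) y$. By lemma \ref{codim}, almost every jet in this open set satisfies \eqref{adm} for all $\xi$. Lemma \ref{sobolev} gives the gain $n/2 - c(n,m)/6$.
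\end{proof}

\begin{proof}[Proof of theorem \ref{generic}]
In the first case, lemma \ref{codim} shows that the inadmissible jets have codimension at least $(\gamma+1)^2 > 2N$. In the second, the jets which are inadmissible for some $\xi$ have codimension at least $(\gamma+1)^2 - (m-1) > d+n$. In both cases the codimension exceeds the dimension of the domain. The closure of a semialgebraic set has the same dimension as the set and is a finite union of submanifolds. By Thom's jet transversality theorem, the maps whose $3$-jets avoid this closure over the given ball form an open dense set. For these maps, the estimates follow from theorem \ref{pointwise}, lemma \ref{sobolev} and a partition of unity.

For sharpness, center the ball at the origin. Let $x',y'$ denote the last $N-\gamma$ coordinates of $x,y$, read the indices $1,\ldots,\gamma$ cyclically, and put
\[ S = x' \cdot y' + \sum_{i=1}^\gamma (x_i^2 y_i + x_{i+1} y_i^2) + \sum_{\substack{i,j \leq \gamma \\ i \neq j,\, j+1}} t_{ij} x_i y_j. \]
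Here the $t_{ij}$ are distinct coordinates of $(x',y')$. There are enough of these, since $\gamma^2 - 2\gamma \leq 2(N-\gamma)$. The matrix $H(0)$ has corank $\gamma$, and the entries of $H(z)$ in the block corresponding to its kernels are independent linear forms. So $H$ meets the manifold of matrices of corank $\gamma$ transversally. Every nearby phase therefore has a point of corank $\gamma$ near the origin, and the lower bound of theorem \ref{pointwise} applies.

For \eqref{radon}, write $x = (u,v)$ and work near $\xi = (1,0,\ldots,0)$, with
\[ \xi \cdot \Phi = \xi \cdot v + \xi_1 \Big( u' \cdot y' + \sum_{i=1}^\gamma (u_i^2 y_i + u_{i+1} y_i^2) \Big) + \sum_{\substack{i,j \leq \gamma \\ i \neq j,\, j+1}} t_{ij} u_i y_j. \]
Now the $t_{ij}$ are distinct members of the list consisting of $\xi_2,\ldots,\xi_m$ and the products of $\xi_1$ with the coordinates of $(u',y',v)$. The list has $2d - 1 - 2\gamma \geq \gamma^2 - 2\gamma$ members. The same argument and lemma \ref{sobolev} finish the proof.
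\end{proof}

\section{Proof of theorem \ref{large}}

The upper bound is a weighted scaling argument, of the kind used in nilpotent approximation (see \cite{cnsw}). Work near a point where $a \neq 0$, taken as the origin. Choose coordinates $x = (u,v) \in \R^n \times \R^m$ with $\Phi_v$ invertible. Changing the last $m$ variables of $f$ by the inverse of $\Phi(0,\cdot,y)$, we arrange that $\Phi(0,v,y) = v$. We then take $\Phi(u,v,0)$ as the new variable $v$. These changes preserve the Sobolev spaces locally. Afterwards $\Phi = v + \Psi$, where $\Psi$ vanishes if $u=0$ or $y=0$. In particular, every Taylor monomial of $\Psi$ contains a factor $u_i y_l$. A linear change of $v$, made on both sides of the operator, preserves this form.

Give $u$ and $y$ weight $1$. We assign weights $\omega_i \in \{2,\ldots,k\}$ to the $v_i$ in stages $j = 2,\ldots,k$. At stage $j$ the unassigned variables have provisional weight $j$, and each $\Psi_i$ has weighted order at least the weight of $v_i$. This holds at stage $2$. If $j<k$, consider the parts of weighted degree $j$ of the unassigned $\Psi_i$. They involve only $u$, $y$ and variables of weight at most $j-2$. Let $D_j$ be the number of monomials of weighted degree $j$ in those variables. After a linear change of the unassigned variables, all but at most $D_j$ of these parts vanish. Assign weight $j$ to the exceptions and pass to stage $j+1$.

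By induction $D_j = O(n^j)$, with a constant depending only on $j$. So if $m \geq C_k n^{k-1}$, some variable survives to the last stage, say $v_m$. All survivors receive weight $k$.

Write $\epsilon^\omega v = (\epsilon^{\omega_i} v_i)_i$. As $\epsilon \to 0$, the maps $\epsilon^{-\omega} \Phi(\epsilon u, \epsilon^\omega v, \epsilon y)$ converge locally uniformly to a polynomial $\Phi_0$ with $\Phi_0(0,v,0) = v$. Suppose that $R$ gains $s > 0$ derivatives. Take an integer $l>s$ and a real $\phi_0 \in C_c^\infty(\R^m)$ with $\phi = \partial_{v_m}^l \phi_0 \neq 0$. Let $\chi \geq 0$ be a bump function at the origin of $\R^n$, and put
\[ f_\epsilon(u,v) = \chi(u/\epsilon) \phi(\epsilon^{-\omega} v), \qquad Q = n + \sum_i \omega_i. \]
Then
\[ \epsilon^{-Q-n} \langle R f_\epsilon, f_\epsilon \rangle \to a(0) \int \chi(u) \chi(y) \phi(\Phi_0(u,v,y)) \phi(v)\, du\, dv\, dy, \]
and the limit is nonzero if $\chi$ has small enough support. On the other hand, $\|f_\epsilon\|_2 \approx \epsilon^{Q/2}$ and $\|f_\epsilon\|_{L^2_{-l}} \lesssim \epsilon^{Q/2 + kl}$. Interpolation gives $\|f_\epsilon\|_{L^2_{-s}} \lesssim \epsilon^{Q/2 + ks}$. Hence $\epsilon^{n} \lesssim \epsilon^{ks}$, so $s \leq n/k$.

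For the lower bound we choose $\Psi$ to be a random multilinear map. As in \cite{g13}, averaging over the coefficients yields a sublevel set estimate. Here that estimate must hold for every $\xi$ at once, so we need high moments. They are supplied by a second application of lemma \ref{cover}. For $w = (w_1,\ldots,w_{k-1}) \in (\R^b)^{k-1}$, write $\tau(w) = w_1 \otimes \cdots \otimes w_{k-1}$.

\begin{lemma} \label{tensor}
Let $1 \leq h \leq b$ be integers, let $\alpha = h + (b/h)^{k-2}$, and suppose $0 < \beta < b - \alpha$. Then
\[ \int_{[-1,1]^{b(k-1)}} \dist(\tau(w), W)^{-\beta}\, dw \leq C \]
uniformly over subspaces $W \subset (\R^b)^{\otimes (k-1)}$ of dimension less than $h^{k-1}$.
\end{lemma}
\begin{proof}
For a linear map $A$ from $(\R^b)^{\otimes j}$ to a Euclidean space, let $\sigma(A)$ be the minimum of $\|A P_U\|$ over subspaces $U$ of dimension $h^j$. For $1 \leq j \leq k-1$ and $z \in \R^b$, put $A_z = A(z \otimes \cdot)$. We claim that
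\begin{equation}
\int_{[-1,1]^b} \sigma(A_z)^{-\beta}\, dz \leq C \sigma(A)^{-\beta}. \label{step}
\end{equation}
The lemma follows by applying \eqref{step} a total of $k-1$ times, starting from $A = P_{W^\perp}$, for which $\sigma(A) = 1$.

By the singular value decomposition, $|A \theta| \geq \sigma(A) |P \theta|$ for all $\theta$, where $P$ is an orthogonal projection with kernel of dimension $h^j - 1$. So it suffices to treat $A = P$. Apply lemma \ref{cover} to $P_z$, with parameter $P$, with $G=0$, and with
\[ \dim U = h^{j-1}, \qquad \dim V = b^j - b^{j-1}. \]
There is always such a $V$ orthogonal to the range of $P_z$, so \eqref{witness} says simply that $\sigma(P_z) \leq r$. Since $P$ maps $Z_{U,V} \otimes U$ into $V^\perp$, we have $h^{j-1} \dim Z_{U,V} \leq h^j + b^{j-1}$. Hence $\dim Z_{U,V} \leq \alpha$. The pairs $(z,P)$ range over a compact set. Therefore $\{z \in [-1,1]^b : \sigma(P_z) \leq r\}$ has measure $O(r^{b - \alpha})$, uniformly in $P$. This proves \eqref{step}.
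\end{proof}

Now put $b = \lfloor 2n/k \rfloor$, take $h$ and $\beta$ as in the lemma, and let $p = h^{k-1}$. For a linear map $F : (\R^b)^{\otimes (k-1)} \to \R^b$, define
\[ I(F) := \big| \{ w \in [-1,1]^{b(k-1)} : |F \tau(w)| \leq 1 \} \big|. \]
Suppose that $F$ has independent standard Gaussian entries, and fix points $w^{(1)}, \ldots, w^{(p)}$. Conditioned on the preceding values, $F \tau(w^{(i)})$ is Gaussian with covariance $d_i^2$ times the identity. Here $d_i$ is the distance from $\tau(w^{(i)})$ to the span of the preceding tensors. The conditional probability that $|F \tau(w^{(i)})| \leq 2/\lambda$ is thus at most $C \min\{1, (\lambda d_i)^{-b}\} \leq C (\lambda d_i)^{-\beta}$. Integrating in $w^{(p)}, \ldots, w^{(1)}$ by lemma \ref{tensor} gives
\[ {\mathbb E}\, I(\lambda F/2)^p \lesssim \lambda^{-\beta p}. \]

Take independent copies $F_1,\ldots,F_m$ of $F$, and put $F_\xi = \sum_i \xi_i F_i$ and $2s = \beta - 2m/p$. For each unit vector $\theta$, Markov's inequality shows that $I(\lambda F_\theta/2) > \lambda^{-2s}$ with probability $O(\lambda^{-2m})$. A $\lambda^{-2}$-net of the unit sphere has $O(\lambda^{2m-2})$ points. By the Borel--Cantelli lemma we may fix the $F_i$ so that $I(\lambda F_\theta/2) \leq \lambda^{-2s}$ throughout the net, for all large dyadic $\lambda$. If $|\theta' - \theta| \leq \lambda^{-2}$ and $\lambda$ is large, then $I(\lambda F_{\theta'}) \leq I(\lambda F_\theta/2)$. Consequently
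\begin{equation}
I(F_\xi) \lesssim |\xi|^{-2s} \qquad (|\xi| \geq 1). \label{sublevel}
\end{equation}

Choose $k$ disjoint blocks $w_0, \ldots, w_{k-1}$, each consisting of $b$ of the $2n$ coordinates $(u,y)$, with $w_0$ taken from $u$ and $w_1$ from $y$. Define
\[ \Phi_i(u,v,y) = v_i + w_0 \cdot F_i \tau(w). \]
Take the amplitude to be $a_1(v) a_2(u,y)$, with $a_2$ supported in $[-1,1]^{2n}$. Multiplication by $a_1$ is harmless, and we omit it. The Fourier transform in $v$ then turns $R$ into a family of oscillatory integral operators with phases $w_0 \cdot F_\xi \tau(w)$. Expanding $a_2$ in a Fourier series, we need only bound these with the indicator of the cube as amplitude.

With all variables except $w_0$ and $w_1$ frozen, the phase is a bilinear form $w_0 \cdot B w_1$. Diagonalizing $B$ shows that the frozen operator has squared norm at most
\[ C \prod_{i=1}^b (1 + \sigma_i(B))^{-1} \lesssim \big| \{ w_1 \in [-1,1]^b : |B w_1| \leq 1 \} \big|. \]
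By the Cauchy--Schwarz inequality in the frozen variables, the full operator has squared norm $O(I(F_\xi))$. Thus \eqref{sublevel} gives \eqref{dyadic}. If $s>0$, the proof of lemma \ref{sobolev} shows that $R$ gains $s$ derivatives. Letting $\beta$ increase to $b - \alpha$, we obtain
\[ 2 s(n,m) \geq b - h - \Big( \frac bh \Big)^{k-2} - \frac{2m}{h^{k-1}}, \qquad 1 \leq h \leq b, \]
the inequality being trivial when the right side is not positive. Take $h = \lceil \eta b \rceil$ with $0<\eta<1$ fixed. If $m = o(n^k)$, the right side is $(1 - \eta - o(1))\, 2n/k$. Since $\eta$ is arbitrary, theorem \ref{large} follows. \qed

\end{document}
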